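# The isoperimetric problem in the complex, quaternionic and Cayley projective planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isoperimetric regions of $\mathbb CP^2$, $\mathbb HP^2$ and $\mathbb OP^2$ are exactly the geodesic balls of at most half the total volume and their complements. The proof rests on a classification of the minimal hypersurfaces of index one in all complex and quaternionic projective spaces and in the Cayley plane. We also show that in every $\mathbb CP^n$ and $\mathbb HP^n$, balls are the only isoperimetric regions up to a fraction of the total volume that does not depend on $n$.

## 1. Introduction

Let $M=\mathbb KP^n$, where $\mathbb K\in\{\mathbb C,\mathbb H,\mathbb O\}$, $n\ge2$, and $n=2$ if $\mathbb K=\mathbb O$. The sectional curvatures lie in $[1,4]$. A conjecture going back to Berger [B, §7.1.2] states that the isoperimetric regions of $M$ are tubes around projective subspaces; see [V, Conjecture 1.1]. For $n=2$ these tubes are the geodesic balls and their complements.

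In their work on the Steklov problem, Castillon and Ruffini [CR] point out that almost nothing was known about the isoperimetric and Faber–Krahn problems in rank one symmetric spaces of nonconstant curvature. The best previous results known to us are the following.

* In the noncompact rank one spaces, the optimality of balls is proved in a recent preprint of Kalaj [K].
* For $\mathbb RP^3$ the problem was solved by Ritoré and Ros [RR]; for $\mathbb RP^n$ see Viana [V]. The two-sided minimal hypersurfaces of index one in $\mathbb RP^n$ were classified by do Carmo, Ritoré and Ros [CRR].
* In $M$, the stable geodesic spheres are known [BCE], and so is the index of the minimal tubes in $\mathbb CP^n$ and $\mathbb HP^n$ [RL]. Balls are isoperimetric below a small volume depending on $M$, by Nardulli [N].

The preprint [Me] announces a solution in all compact rank one spaces by needle decompositions. Later work [V, We] still treats the problem as open, and we do not use [Me].

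**Theorem A.** *Let $M$ be $\mathbb CP^2$, $\mathbb HP^2$ or $\mathbb OP^2$. Let $E\subset M$ have finite perimeter, with $0<|E|\le|M|/2$, and let $B$ be a geodesic ball of the same volume. Then*
$$\operatorname{Per}(E)\ge\operatorname{Per}(B).$$
*Up to null sets, equality holds exactly when $E$ is a ball, or when $|E|=|M|/2$ and $E$ is the complement of a ball.*

Taking complements, this solves the problem for every volume. The usual rearrangement argument then gives the Faber–Krahn inequality $\lambda_1(\Omega)\ge\lambda_1(B)$ in these spaces whenever $|\Omega|=|B|\le|M|/2$.

**Theorem B.** *For every $\mathbb K$ and $n$ as above, a closed embedded minimal hypersurface of $\mathbb KP^n$ of Morse index at most one is a tube around a projective subspace $\mathbb KP^j$, $0\le j<n$. The hypersurface may a priori have a singular set of codimension seven.*

**Theorem C.** *There is a universal constant $c>0$ such that, in every $\mathbb CP^n$ and $\mathbb HP^n$, the isoperimetric regions of volume at most $c|M|$ are exactly the geodesic balls.*

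The balls in Theorem C have radii up to $\pi/2-O(n^{-1/2})$, and the diameter of $M$ is $\pi/2$. We do not settle the remaining volumes when $n\ge3$.

**Method.** Theorem B follows from a sum-of-squares formula for the second variation. The test functions are modelled on those of [CRR] and [V], and tracing over a matrix embedding goes back to Lawson and Simons [LS]. Together with Zhou's min-max theorem [Z], Theorem B determines the width of $M$. A Bochner identity gives a differential inequality of Bavard–Pansu type [BP] that is sharp for balls. If some set had less perimeter than the ball, this inequality would produce a sweepout of $M$ lying below the width.

## 2. Preliminaries

Put
$$k=\dim_{\mathbb R}\mathbb K,\quad \kappa=k-1,\quad p=k(n-1),\quad N=p+\kappa=\dim M-1,\quad m=p+2\kappa .$$
The Ricci curvature of $M$ is $p+4\kappa$.

### 2.1. Spheres

The sphere of radius $r$ has principal curvatures $\cot r$ and $2\cot 2r$, with multiplicities $p$ and $\kappa$. Its area is $P(r)=\mathrm{const}\cdot\sin^Nr\cos^\kappa r$, and its mean curvature is
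$$h(r)=P'(r)/P(r)=N\cot r-\kappa\tan r .$$
The number $q_r=-h'(r)>0$ is the value of $|A|^2+\mathrm{Ric}$ on this sphere.

Let $r_*$ be the zero of $h$, and put $W=P(r_*)$ and $v_*=|B_{r_*}|$. Define $I$ by $I(|B_r|)=P(r)$. Then $I'=h(r)$ and $I''=-q_r/P(r)$, so $I$ is strictly increasing on $[0,v_*]$.

### 2.2. Hypersurfaces

Throughout, $\Sigma$ is a smooth embedded hypersurface with unit normal $Z$, shape operator $A=\nabla Z$, and constant mean curvature $H=\operatorname{tr}A$. We assume that the singular set $\overline\Sigma\setminus\Sigma$ is compact, of Hausdorff dimension at most $N-7$, and that $\Sigma$ has area $O(r^N)$ in balls of radius $r$. The complement of such a singular set in $M$ is simply connected, so a unit normal always exists.

Write
$$q=|A|^2+p+4\kappa,\qquad L=\Delta+q,\qquad Q(\varphi)=\int_\Sigma|\nabla\varphi|^2-q\varphi^2 .$$
The index of $\Sigma$ is the index of $Q$ on $C_c^\infty(\Sigma)$. For vector-valued functions, $Q$ is summed over orthonormal components. A bar over a function denotes its average on $\Sigma$.

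There are cutoffs $\chi_j\in C_c^\infty(\Sigma)$ with $0\le\chi_j\le1$ and $\int|\nabla\chi_j|^2\to0$, equal to $1$ on any given compact set for large $j$ [MR]. Hence $\int\operatorname{div}U=0$ for every smooth field $U\in L^2$ with integrable divergence. When $\int|A|^2<\infty$, this justifies all integrations by parts below. Let $\mathcal F$ be the space of bounded smooth functions with gradient in $L^2$.

**Lemma 1.** *Suppose $\Sigma$ has index at most one. Then $\Sigma$ is connected and $\int|A|^2<\infty$.*

*Suppose also that $\omega\not\equiv0$ is smooth and bounded, and that $Q(\varphi)\ge0$ for all $\varphi\in C_c^\infty$ with $\int\omega\varphi=0$. Then the same holds for $\varphi\in\mathcal F$, and equality implies $L\varphi\in\mathbb R\omega$.*

*Proof.* On each component, $Q(\chi_j)<0$ for large $j$, so there is only one component. Fix $\varphi_0\in C_c^\infty$ with $Q(\varphi_0)<0$. Since $Q\ge0$ on the $Q$-orthogonal complement of $\varphi_0$,
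$$Q(\chi_j)\ge Q(\chi_j,\varphi_0)^2/Q(\varphi_0).$$
The right side is eventually constant, so $\int q<\infty$.

For the second statement, fix $\psi\in C_c^\infty$ with $\int\omega\psi=1$. Approximate $\varphi$ by $\chi_j\varphi-(\int\omega\chi_j\varphi)\psi$. The equality statement is the Euler–Lagrange equation. ∎

### 2.3. The matrix model

Let $\mathcal J$ be the algebra of Hermitian $(n+1)\times(n+1)$ matrices over $\mathbb K$, with product $S\circ T=(ST+TS)/2$. On all matrices we use $\langle S,T\rangle=\operatorname{Re}\operatorname{tr}(ST^*)$, with norm $\|\cdot\|$. Then
$$M=\{X\in\mathcal J:X^2=X,\ \operatorname{tr}X=1\},$$
with metric $\frac12\langle\cdot,\cdot\rangle$. We use the following standard facts; see [H, Ch. 14] for $\mathbb O$.

* The form $\langle S\circ T,U\rangle$ is symmetric in its three arguments.
* Automorphisms of $\mathcal J$ are isometries, and they act transitively on the unit tangent bundle of $M$.
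* If $K$ is skew-Hermitian, and traceless when $\mathbb K=\mathbb O$, then $S\mapsto KS-SK$ is a derivation of $\mathcal J$.
* For $\mathbb K=\mathbb O$, one automorphism can be chosen to make any two given elements of $\mathcal J$ complex matrices.

For the last fact, diagonalize the first element. The group $\mathrm{Spin}(8)$ fixing the diagonal is transitive on $S^7\times S^7$, so two off-diagonal entries of the second element can be made real. Then $G_2$ moves the third entry into $\mathbb C$.

Let $e_0,\dots,e_n$ be the standard columns. For columns $u,v$ put $u\cdot v=\operatorname{Re}u^*v$ and $u\odot v=uv^*+vu^*$. At $X=e_0e_0^*$, tangent vectors are identified isometrically with columns $u$ having $u_0=0$. The corresponding matrix is $\hat u=u\odot e_0$. For $|u|=1$, the geodesic in direction $u$ is $X\cos^2t+\hat u\sin t\cos t+uu^*\sin^2t$. So the second fundamental form of $M\subset\mathcal J$ is
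$$\mathrm{II}(u,v)=u\odot v-2(u\cdot v)X=2\hat u\circ\hat v-4(u\cdot v)X .$$

Regard the position $X$ and the normal $Z$ as $\mathcal J$-valued functions on $\Sigma$, and set
$$Y=Z^2-X,\qquad D=X-Y .$$
For pointwise computations we move to *standard position*:
$$X=e_0e_0^*,\qquad Z=\hat e_1,\qquad Y=e_1e_1^* .$$

Then $T\Sigma=\mathcal V\oplus\mathcal D$. Here $\mathcal V$ has basis $\xi_a=e_1\varepsilon_a$, where $\varepsilon_1,\dots,\varepsilon_\kappa$ are orthonormal imaginary units, and $\mathcal D=\{y:y_0=y_1=0\}$. These are the eigenspaces of the normal curvature operator for the eigenvalues $4$ and $1$. The maps $J_ay=y\varepsilon_a$ are anticommuting orthogonal complex structures on $\mathcal D$.

Let $A_{\mathcal V},A_{\mathcal D}$ be the diagonal blocks of $A$, and let $(u_i)$ be an orthonormal basis of $T\Sigma$. Define
$$\alpha=\tfrac1\kappa\operatorname{tr}A_{\mathcal V},\qquad \beta_a=(A\xi_a)^{\mathcal D},\qquad b=-\tfrac1\kappa\sum_aJ_a\beta_a,$$
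$$\eta=\alpha e_1+b,\qquad G=\sum_iu_i\odot Au_i .$$
We have $|\beta|^2:=\sum|\beta_a|^2\ge\kappa|b|^2$. The symmetry of $A$ gives
$$Ge_0=0,\qquad Ge_1=2\kappa\eta,\qquad Z\circ G=\kappa\hat\eta .$$
Since $G=\sum\mathrm{II}(u_i,Au_i)+2HX$, both $G$ and $b$ are invariantly defined.

**Lemma 2.** *On $\Sigma$,*
$$\Delta X=2k\mathbf 1-2(m+1)X-2Y-HZ,\tag{1}$$
$$LZ=4\kappa Z+2G-2H(X+Y),\tag{2}$$
$$\|\nabla D\|^2-q\|D\|^2=-2\sum_a|A\xi_a|^2,\qquad\langle X,LD\rangle=|A|^2-p,\tag{3}$$
$$(\nabla_u\xi_a)^{\mathcal D}=J_a(Au)^{\mathcal D}.\tag{4}$$
*In (4), $\xi_a$ is extended as any section of $\mathcal V$.*

*Proof.* Formula (1) is $\Delta X=\sum\mathrm{II}(u_i,u_i)-HZ$. Next,
$$dZ(u)=\widehat{Au}+2\hat u\circ Z=\widehat{Au}+u^{\mathcal D}\odot e_1 .$$
The Codazzi equation gives $\operatorname{div}A=0$, because $H$ is constant and $M$ is Einstein. Differentiating again,
$$\Delta Z=-|A|^2Z+(G-2HX)+2\Delta X\circ Z+2\sum_i\hat u_i\circ dZ(u_i).$$
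The last two terms equal $-2pZ-2H(X+Y)$ and $G+2HX+pZ$, respectively. This proves (2).

From $Y=Z^2-X$ we get $dY(u)=(Au)^{\mathcal D}\odot e_1-\widehat{u^{\mathcal V}}$, and so
$$dD(u)=2\widehat{u^{\mathcal V}}+\widehat{u^{\mathcal D}}-(Au)^{\mathcal D}\odot e_1 .$$
Since $\|D\|^2=2$, the first part of (3) follows. For the second, apply $\Delta$ to $\langle X,D\rangle=1$, using $\langle\Delta X,D\rangle=-2m$ and $\langle\nabla X,\nabla D\rangle=2m$.

Finally, $V=Z$ and $V=\hat\xi_a$ satisfy $V=2Y\circ V$. Any first-order variation of this relation gives
$$\dot V_{j0}=\dot Y_{j1}V_{10}\qquad(j\ge2).\tag{5}$$
Taking the derivative along $u$ yields (4). ∎

By (4), the mean curvature vectors of the two distributions are
$$H_{\mathcal V}=\sum_a(\nabla_{\xi_a}\xi_a)^{\mathcal D}=-\kappa b,\qquad H_{\mathcal D}=-\sum_a\operatorname{tr}(J_aA_{\mathcal D})\,\xi_a=0 .$$
Let $\nabla^{\mathcal V}$ denote the $\mathcal V$-part of the gradient. Then $\operatorname{div}\nabla^{\mathcal V}f=\sum_a\nabla^2f(\xi_a,\xi_a)+df(H_{\mathcal V})$. As $\mathrm{II}(\xi_a,\xi_a)=-2D$, we obtain
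$$\operatorname{div}\nabla^{\mathcal V}X=-\kappa(2D+\hat\eta).\tag{6}$$

## 3. A sharp curvature estimate

**Lemma 3.** *On $\Sigma$,*
$$|A|^2=p+\alpha H+\operatorname{div}b+\mathcal E,\tag{7}$$
*where*
$$\mathcal E=|A_{\mathcal V}-\alpha|^2+\tfrac1\kappa|\beta|^2+2(|\beta|^2-\kappa|b|^2)+\tfrac1{2\kappa}\sum_a|[J_a,A_{\mathcal D}]|^2\ \ge0 .$$

*Proof.* Walczak's formula [W] for orthogonal complementary distributions reads
$$\operatorname{div}(H_{\mathcal V}+H_{\mathcal D})=K_{\rm mix}+s_{\mathcal V}+s_{\mathcal D}-|H_{\mathcal V}|^2-|H_{\mathcal D}|^2 .$$
Here $K_{\rm mix}$ is the sum of the mixed sectional curvatures of $\Sigma$,
$$s_{\mathcal V}=\sum_{a,c}(\nabla_{\xi_a}\xi_c)^{\mathcal D}\cdot(\nabla_{\xi_c}\xi_a)^{\mathcal D},$$
and $s_{\mathcal D}$ is defined in the same way with the distributions exchanged.

Mixed planes have ambient curvature $1$. The Gauss equation and (4) therefore give
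$$K_{\rm mix}=\kappa p+\kappa\alpha(H-\kappa\alpha)-|\beta|^2,$$
$$s_{\mathcal V}=\sum_{a,c}J_c\beta_a\cdot J_a\beta_c=2|\beta|^2-\kappa^2|b|^2,$$
$$s_{\mathcal D}=\sum_a\operatorname{tr}\big((J_aA_{\mathcal D})^2\big)=-\kappa|A_{\mathcal D}|^2+\tfrac12\sum_a|[J_a,A_{\mathcal D}]|^2 .$$
Now substitute $|A|^2=\kappa\alpha^2+|A_{\mathcal V}-\alpha|^2+2|\beta|^2+|A_{\mathcal D}|^2$. ∎

**Proposition 4.** *If $H=h(r)$ with $0<r\le r_*$, then $\bar q\ge q_r$. If $r<r_*$ and equality holds, then the closure of each component of $\Sigma$ is a geodesic sphere of radius $r$ with outer normal $Z$.*

*Proof.* We may assume $\int|A|^2<\infty$. Put $t=\frac1p\operatorname{tr}A_{\mathcal D}-\alpha$, so that $\alpha=(H-pt)/N$. Cauchy–Schwarz on the diagonal blocks, and integration of (7), give respectively
$$|A|^2\ge\frac{H^2+\kappa p\,t^2}{N},\qquad \overline{|A|^2}\ge p+\frac{H^2-pH\bar t}{N}.$$
On the sphere of radius $r$ we have $t=\tan r$, and both are equalities. If $\bar t\ge\tan r$, the first inequality proves the claim. If $\bar t<\tan r$, the second proves it, strictly when $H>0$.

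Equality with $H>0$ thus forces $A_{\mathcal V}=2\cot2r$ and $A_{\mathcal D}=\cot r$. By the Jacobi equation, the map $X\mapsto\exp_X(-rZ)$ then has zero differential. So each component lies in a sphere of radius $r$. It is open and closed in that sphere minus the singular set, which is connected. ∎

## 4. A formula for the second variation

In this section we assume $\int|A|^2<\infty$.

**Lemma 5.** *If $\delta$ is a derivation of $\mathcal J$, then $\langle\delta Y,Z\rangle=-\langle\delta X,Z\rangle$ and*
$$\int\langle\delta X,Z\rangle=\int\langle\delta Y,G\rangle=0 .$$

*Proof.* The map $\delta$ is skew-symmetric, and the automorphisms it generates preserve $\operatorname{tr}Z^3$. Hence $\langle\delta(Z^2),Z\rangle=0$, which is the first claim.

The field $X\mapsto\delta X$ is Killing. Its flux form is closed, and it is exact because $H^N(M;\mathbb R)=0$. So the first integral vanishes.

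For the second, let $U=\sum_a\langle\hat\xi_a,\delta Z\rangle\xi_a$. By (6),
$$\operatorname{div}U=-\kappa\langle2D+\hat\eta,\delta Z\rangle+\sum_a\langle\hat\xi_a,\delta\widehat{A\xi_a}\rangle .$$
In standard position, $\delta Y\in T_YM$ is supported in row and column $1$ and has zero diagonal. Let $y$ be the $\mathcal D$-part of that column. By (5), the $\mathcal D$-parts of column $0$ of $\delta Z$ and $\delta\hat\xi_a$ are $y$ and $J_ay$. Therefore
$$\langle\hat\eta,\delta Z\rangle=2b\cdot y,\qquad\sum_a\langle\hat\xi_a,\delta\widehat{A\xi_a}\rangle=-2\kappa\,b\cdot y,\qquad\langle\delta Y,G\rangle=4\kappa\,b\cdot y .$$
In the middle sum the block $A_{\mathcal V}$ drops out because it is symmetric. Thus $\operatorname{div}U=4\kappa\langle\delta X,Z\rangle-\langle\delta Y,G\rangle$, and we integrate. ∎

Let $C$ be a constant square matrix over $\mathbb K$. **If $\mathbb K=\mathbb O$, we require that $C$ have complex entries and real trace.** Write $C=C_++C_-$ for its Hermitian and skew-Hermitian parts. Then $\delta S=\frac12(C_-S-SC_-)$ is a derivation. For $S\in\mathcal J$, the Hermitian parts of $SC$ and $SC^*$ are $C_+\circ S-\delta S$ and $C_+\circ S+\delta S$. For $S,T\in\mathcal J$,
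$$\langle SC,T\rangle=\langle S,TC^*\rangle,\qquad\langle SC,TC\rangle=\langle CC^*,S\circ T\rangle .$$
These identities also hold over $\mathbb O$, since $(xc)c'=x(cc')$ for $c,c'\in\mathbb C$.

In standard position, $C_+\circ Y-\delta Y$ is supported in row and column $1$. Define a column $\nu$, with $\nu_1$ real, by
$$C_+\circ Y-\delta Y=\tfrac12\,\nu\odot e_1 .$$

**Lemma 6.** $|\nu|\le\|YC\|$.

*Proof.* We have $CC^*=C_+^2+2\delta C_+-C_-^2$, and in standard position
$$|\nu|^2=\langle C_+^2,Y\rangle-2\langle C_+,\delta Y\rangle+2\|\delta Y\|^2.$$
Hence
$$\Gamma:=\|YC\|^2-|\nu|^2=-\langle C_-^2,Y\rangle-2\|\delta Y\|^2 .$$
For $\mathbb K=\mathbb C,\mathbb H$, standard position is reached by a unitary conjugation, and there $\Gamma=|(C_-)_{11}|^2$.

For $\mathbb K=\mathbb O$, conjugate instead by $SU(3)$, which acts by automorphisms, so that $C_-=iT$ with $T=\operatorname{diag}(t_0,t_1,t_2)$ real and traceless. Let $Y'$ be the entrywise orthogonal projection of $Y$ onto $\mathbb C$. It is positive semidefinite, since $\langle Y',S^2\rangle=\langle Y,S^2\rangle\ge0$ for complex Hermitian $S$.

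Every $Y\in M$ satisfies $|Y_{rs}|^2=Y_{rr}Y_{ss}$, and $i$ anticommutes with $\mathbb C^\perp$. So
$$2\|\delta Y\|^2=\sum_{r<s}\big[(t_r+t_s)^2Y_{rr}Y_{ss}-4t_rt_s|Y'_{rs}|^2\big].$$
Using $\operatorname{tr}Y=1$, we get $\Gamma=2\operatorname{tr}\big((TY')^2\big)-(\operatorname{tr}TY')^2$.

Let $\mu_1\le\mu_2\le\mu_3$ be the eigenvalues of $Y'^{1/2}TY'^{1/2}$. This matrix is not definite, because $T$ is traceless. Hence $\mu_1\mu_3\le0$, and
$$\Gamma=(\mu_1-\mu_2+\mu_3)^2-4\mu_1\mu_3\ge0 .\qquad∎$$

**Proposition 7.** *We have*
$$Q(ZC)=\int\Big(2H\langle C,ZC\rangle-8\kappa\|YC\|^2\Big),\tag{8}$$
$$Q(D+ZC)=2H\int\langle C,2D+ZC\rangle-\int\mathcal R,\tag{9}$$
*where $\mathcal R$ is the following sum of three nonnegative terms:*
$$\mathcal R=2\Big(\sum_a|A\xi_a|^2-\kappa|\eta|^2\Big)+2\kappa|\eta-2\nu|^2+8\kappa\big(\|YC\|^2-|\nu|^2\big).$$

*Proof.* By (2), $Z\circ LZ=4\kappa(X+Y)+2\kappa\hat\eta-2HZ$. By (6), its integral equals $\int(8\kappa Y-2HZ)$. Pairing with $-CC^*$ gives (8).

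The cross term is $Q(D,ZC)=-\int\langle C_+\circ D+\delta D,LZ\rangle$. By (2) and the first claim of Lemma 5,
$$\langle C_+\circ D,LZ\rangle=-2\langle C_+\circ Y,G\rangle-2H\langle C,D\rangle,$$
$$\langle\delta D,LZ\rangle=8\kappa\langle\delta X,Z\rangle-2\langle\delta Y,G\rangle .$$
The two integral identities of Lemma 5 now give
$$Q(D,ZC)=\int\Big(2\langle C_+\circ Y-\delta Y,G\rangle+2H\langle C,D\rangle\Big)=\int\Big(4\kappa\,\eta\cdot\nu+2H\langle C,D\rangle\Big).$$
By (3), $Q(D)=-2\int\sum|A\xi_a|^2$. Adding the terms and completing the square gives (9).

The first bracket in $\mathcal R$ equals $|A_{\mathcal V}-\alpha|^2+|\beta|^2-\kappa|b|^2\ge0$. The last is nonnegative by Lemma 6. ∎

**Lemma 8.** *Suppose that $\Sigma$ is connected, $\mathcal R\equiv0$ and $L(D+ZC)=0$. Suppose also that $H=0$, or that $C=t\mathbf 1$ with $t$ real. Then $\overline\Sigma$ is a tube around a projective subspace.*

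*Proof.* Since $2\nu=\eta$, we have $\nu_0=0$. With Lemma 5 this gives
$$0=\langle Z,C_+\circ Y-\delta Y\rangle=\langle Z,C_+\circ X+\delta X\rangle .$$
The matrix $C_+\circ X+\delta X$ is supported in row and column $0$. So (2) yields $\langle X,(LZ)C\rangle=-2H\langle C,X\rangle$. This equals $-\alpha H$ in both cases, since $C=t\mathbf1$ implies $\alpha=2t$.

By (3), the equation $\langle X,L(D+ZC)\rangle=0$ becomes
$$|A|^2=p+\alpha H .\tag{10}$$
Integrating (7) gives $\mathcal E\equiv0$. Thus $\beta=0$, $A_{\mathcal V}=\alpha$, and $A_{\mathcal D}$ commutes with every $J_a$.

Suppose $n=2$, so that $\mathcal D=\mathbb K$. Then $A_{\mathcal D}$ is left multiplication by $\lambda=A_{\mathcal D}(1)$, and $\lambda$ is real by symmetry. Equation (10) reads $\lambda^2=1+\alpha\lambda$. Hence $N\lambda^2-H\lambda-\kappa=0$, so $\lambda$ is a nonzero constant. After reversing $Z$ if necessary, $\lambda=\cot r$ and $\alpha=2\cot2r$ for some $r\in(0,\pi/2)$. As in Proposition 4, $\overline\Sigma$ is a geodesic sphere.

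For $n\ge3$ we use two local classification theorems.

* In $\mathbb CP^n$, a connected hypersurface whose shape operator commutes with the tangential part of the complex structure is an open part of a tube around some $\mathbb CP^j$ (Okumura [O]).
* In $\mathbb HP^n$, a connected hypersurface with $A\mathcal V\subset\mathcal V$ is an open part of a tube around some $\mathbb HP^j$ or around $\mathbb CP^n$ (Berndt [Be]). On tubes around $\mathbb CP^n$ the block $A_{\mathcal V}$ is not scalar, so these are excluded.

As before, $\overline\Sigma$ is then the whole tube. ∎

## 5. Index one and the width

### Proof of Theorem B

Let $H=0$ and let $\Sigma$ have index at most one. Choose $\varphi_0\in C_c^\infty$ with $Q(\varphi_0)<0$, and apply Lemma 1 with $\omega=L\varphi_0$. In its equality case, pairing $L\varphi\in\mathbb R\omega$ with $\varphi_0$ shows that $L\varphi=0$. Put
$$z=\int\omega Z,\qquad d=\int\omega D .$$
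If $\mathbb K=\mathbb O$, move $\Sigma$ by an isometry so that $z$ and $d$ are complex.

*Case 1: $z$ is invertible.* Take $C=-z^{-1}d$. Over $\mathbb O$ this is an allowed choice, because a product of two complex Hermitian matrices has real trace. Since $\int\omega(D+ZC)=0$,
$$0\le Q(D+ZC)=-\int\mathcal R\le0 .$$
So $\mathcal R\equiv0$ and $L(D+ZC)=0$, and Lemma 8 applies.

*Case 2: $z$ is singular.* We show that this cannot occur. Choose a rank one projection $\Pi\in M$, complex if $\mathbb K=\mathbb O$, with $z\Pi=0$. Then $Q(Z\Pi)\ge0$, and (8) forces $\langle\Pi,Y\rangle\equiv0$. So in standard position, row and column $1$ of $\Pi$ vanish.

For $f=\langle\Pi,X\rangle$ this gives $\nabla^{\mathcal V}f=0$ and $|\nabla f|^2=4f(1-f)$. By (6) and (1),
$$df(b)=-2f,\qquad\Delta f=2k-2(m+1)f .$$
Let $s^2$ be the variance of $f$ on $\Sigma$. Integration gives
$$\bar f=\frac k{m+1}<\frac12,\qquad\overline{|\nabla f|^2}=2(m+1)s^2,\qquad s^2=\frac{2\bar f(1-\bar f)}{m+3}.$$
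By (7), $q\ge2m+\operatorname{div}b$. So for $\varphi=c_0+c_1(f-\bar f)$,
$$Q(\varphi)\le\int\Big(|\nabla\varphi|^2-2m\varphi^2+2\varphi\,d\varphi(b)\Big)=-2|\Sigma|\big(mc_0^2+2\bar fc_0c_1+s^2c_1^2\big).$$
Since $m\ge4$ and $\bar f<\frac12$, we have $ms^2>\bar f^2$. Thus $Q$ is negative definite on a two-dimensional subspace of $\mathcal F$. Multiplying by $\chi_j$ shows that the index is at least two, a contradiction. ∎

### The width

We use Zhou's theorem [Z, Theorems 1.1 and 1.2, and §5]. Since $M$ has positive Ricci curvature and is simply connected, it gives the following statement.

> There is a minimal hypersurface $\Sigma\subset M$ as in §2.2, of index one, such that $|\Sigma|\le\sup_t\operatorname{Per}(E_t)$ for every $L^1$-continuous path of finite perimeter sets with $E_0=\emptyset$ and $E_1=M$.

The nonorientable alternative in [Z] is excluded by the remark on unit normals in §2.2. No condition on concentration of mass is required in [Z].

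By Theorem B, this $\Sigma$ is a minimal tube. When $n=2$, a tube around $\mathbb KP^1$ is a sphere about the polar point, so $\Sigma$ is a sphere of radius $r_*$.

**Corollary 9.** *If $n=2$, every $L^1$-continuous path from $\emptyset$ to $M$ satisfies $\sup_t\operatorname{Per}(E_t)\ge W$.*

## 6. Proof of Theorem A

### 6.1. Comparison with balls

Call $E$, with $0<|E|<|M|$, a *local minimizer* if it minimizes perimeter among sets of the same volume that are sufficiently close to it in $L^1$. The regularity theory for isoperimetric sets uses only such competitors [M, Ma]. So the regular part $\Sigma$ of $\partial E$, with its outer normal, is as in §2.2.

Flow $E$ by a vector field that equals $\chi_jZ$ on $\Sigma$ and vanishes near the singular set. Let $\phi_j(w)$ be the perimeter of the flowed set of volume $w$. At $v=|E|$, the variation formulas give
$$\phi_j(v)=\operatorname{Per}(E),\qquad\phi_j'(v)=H,\qquad\phi_j''(v)=\frac{Q(\chi_j)}{(\int\chi_j)^2}\longrightarrow-\frac{\bar q}{\operatorname{Per}(E)}\in[-\infty,0).\tag{11}$$

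We say that a local minimizer $E$ *realizes* a function $F$ at $v=|E|$ if $F(v)=\operatorname{Per}(E)$ and, for each $j$, $F\le\phi_j$ near $v$. A continuous function realized at every point of an interval has an upper support with negative second derivative at every point. It is therefore strictly concave.

**Lemma 10.** *Let $F$ be continuous on $[0,v_1]$ and realized at every point of $(0,v_1)$. Suppose that for some $r_1\in(0,r_*]$,*
$$F(0)=0,\qquad F(v_1)=P(r_1),\qquad F'(v_1^-)\ge h(r_1).$$
*Then $v_1\le|B_{r_1}|$ and $F\ge I$ on $[0,v_1]$. If $F(v)=I(v)$ for some $v\in(0,v_1)$, then every set realizing $F$ at $v$ is a ball.*

*Proof.* The function $F$ is strictly concave and increasing. On $(0,v_1)$ define $\rho(v),R(v)\in(0,r_1)$ by
$$h(\rho(v))=F'(v^+),\qquad P(R(v))=F(v).$$
Both are increasing. At almost every $v$, the function $F$ has a second-order expansion, and (11) and Proposition 4 give $FF''\le-q_\rho$. Since $F''=-q_\rho\rho'$, we get $\rho'\ge1/F$. Hence
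$$(\log P(\rho))'=h(\rho)\rho'\ge(\log F)'\quad\text{a.e.}$$
The function $\log P(\rho)$ is increasing and $\log F$ is locally Lipschitz, so $P(\rho)/F$ is nondecreasing. Its limit at $v_1$ is at most $1$. Thus $\rho\le R$, and $F'\ge h(R)$. It follows that
$$\frac d{dv}|B_{R(v)}|=\frac{F'}{h(R)}\ge1\quad\text{a.e.}$$
So $|B_{R(v)}|\ge v$. This gives $v_1\le|B_{r_1}|$ and $F(v)=I(|B_{R(v)}|)\ge I(v)$.

Now suppose $F(v)=I(v)$ with $v=|B_r|\in(0,v_1)$, and let $E$ realize $F$ at $v$. Then each $\phi_j$ touches $I$ from above at $v$. By (11), $H=h(r)>0$ and $\bar q\le q_r$. By Proposition 4, $\partial E$ consists of spheres of radius $r$ with their outer normals. Since $\operatorname{Per}(E)=P(r)$, there is exactly one. ∎

### 6.2. Components of a sublevel set

Write $E\sim E'$ if the two sets are joined by an $L^1$-continuous path with $\sup_t\operatorname{Per}(E_t)<W$. This is an equivalence relation on sets of perimeter less than $W$, and it is preserved by taking complements. The next lemma is a simple form of the interpolation used in Almgren–Pitts theory.

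**Lemma 11.** *If $E_j\to E$ in $L^1$ and $\limsup\operatorname{Per}(E_j)<W$, then $E_j\sim E$ for all large $j$.*

*Proof.* It suffices to prove this along a subsequence of any given subsequence, so assume $\sum|E_j\triangle E|<\infty$. Choose $\epsilon>0$ with $\limsup\operatorname{Per}(E_j)<W-3\epsilon$.

Cover $M$ by balls $B(x_i,r)$, $1\le i\le l$, with $r<r_*$ and $P(r)<\epsilon$. By the coarea formula, we can choose $r$ so that the boundary spheres carry none of the perimeter of $E$ or of any $E_j$, and the traces of $E_j$ on them converge in $L^1$ to those of $E$.

Let $U_i$ be the union of the first $i$ balls, and put $E_j^i=(E\cap U_i)\cup(E_j\setminus U_i)$. Thus $E_j^0=E_j$ and $E_j^l=E$. Cutting and pasting, followed by lower semicontinuity of perimeter in $U_i$, gives
$$\operatorname{Per}(E_j^i)\le\operatorname{Per}(E;U_i)+\operatorname{Per}(E_j;M\setminus U_i)+o(1)\le\operatorname{Per}(E_j)+o(1).$$
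So all these perimeters are below $W-2\epsilon$ for large $j$.

The sets $E_j^{i-1}$ and $E_j^i$ agree outside $B(x_i,r)$. Removing $B(x_i,t)$ from each, for $0\le t\le r$, joins both to the same set and adds at most $\epsilon$ to the perimeter. ∎

### 6.3. Conclusion

Let $n=2$. With $u=\sin^2r$, the fraction $|B_r|/|M|$ equals
$$u^2,\qquad u^4(5-4u),\qquad u^8(165-440u+396u^2-120u^3)$$
for $k=2,4,8$. At $r_*$ we have $u=\frac34,\frac7{10},\frac{15}{22}$, and the values are $0.5625$, $0.528\ldots$ and $0.516\ldots$ Hence $v_*>|M|/2$.

Suppose that $0<|E|\le|M|/2$ and $\operatorname{Per}(E)\le I(|E|)$. Then $\operatorname{Per}(E)<W$. Let $\mathcal C$ be the equivalence class of $E$, and for $0\le v\le|M|$ put
$$F(v)=\min\Big\{W,\ \inf\{\operatorname{Per}(E'):E'\in\mathcal C,\ |E'|=v\}\Big\}.$$

By compactness of sets of bounded perimeter and Lemma 11, $F$ is lower semicontinuous, and the infimum is attained whenever $F(v)<W$. In particular, $F>0$ on $(0,|M|)$.

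If $0<F(v)<W$, Lemma 11 shows that every set attaining the infimum is a local minimizer. Its small deformations remain in $\mathcal C$, so it realizes $F$. Hence $F$ is upper semicontinuous at such $v$. Upper semicontinuity is trivial where $F=W$. Where $F=0$, it follows by using small balls or their complements. So $F$ is continuous.

Let $(v_0,v_1)$ be the component of $\{0<F<W\}$ containing $|E|$. On it $F$ is concave, and at each endpoint $F$ equals $0$ or $W$.

* The endpoint values are not both $W$, by concavity.
* They are not both $0$. Otherwise $\emptyset$ and $M$ would both lie in $\mathcal C$, contrary to Corollary 9.

So, for $E^*=E$ or $E^*=M\setminus E$, the function $F$ built from the class of $E^*$ has $v_0=0$, $F(0)=0$ and $F(v_1)=W$. Also $F'(v_1^-)\ge0=h(r_*)$. Lemma 10 gives $|E^*|<v_1\le v_*$ and
$$I(|E^*|)\le F(|E^*|)\le\operatorname{Per}(E)\le I(|E|).$$
But $|E^*|\ge|E|$, and $I$ is strictly increasing on $[0,v_*]$. So $|E^*|=|E|$, and all these inequalities are equalities. Thus $E^*$ realizes $F$, and by Lemma 10 it is a ball. This proves both the inequality and the equality statement. ∎

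## 7. Proof of Theorem C

Let $\mathbb K=\mathbb C$ or $\mathbb H$, and let $\Sigma$ be the regular boundary of an isoperimetric region, with $H>0$. It is stable under volume-preserving variations, so Lemma 1 applies with $\omega=1$. Put $z=\bar Z$ and $d=\bar D$. Both are traceless.

**Lemma 12.** *If $z$ has exactly one nonpositive eigenvalue, the region is a ball.*

*Proof.* Diagonalize $z$, with $z_1,\dots,z_n>0$ and $z_0=-\sum_{j\ge1}z_j$. For $C=-z^{-1}d$, the function $\Phi=D+ZC$ has mean zero. By (9),
$$0\le Q(\Phi)=-2H|\Sigma|\Big[\sum_i\frac{d_{ii}^2}{z_i}+\sum_{i<j}|d_{ij}|^2\Big(\frac1{z_i}+\frac1{z_j}\Big)\Big]-\int\mathcal R .$$
The coefficients $1/z_i+1/z_j$ are positive, since $n\ge2$. The first sum is nonnegative by Cauchy–Schwarz, since $\operatorname{tr}d=0$. So all terms vanish. Hence $d$ is a real multiple of $z$, $C$ is a real scalar, and $\mathcal R\equiv0$.

By Lemma 1, $L\Phi$ is a constant matrix $\Lambda$. The right side of (9) is stationary at this $C$, because $\int\Phi=0$ and $\int\mathcal R$ attains its minimum there. Hence, for every $C'$,
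$$0=Q(\Phi,ZC')=-|\Sigma|\langle\Lambda,zC'\rangle .$$
So $\Lambda=0$. By Lemma 8, the region is a tubular neighbourhood of some $\mathbb KP^j$. By symmetry, $z$ is then a negative scalar on the corresponding $\mathbb K^{j+1}$. Thus $j=0$. ∎

**Lemma 13.** *If $H^2>48m$ and $k+H\le(m+1)/8$, then $z$ has exactly one nonpositive eigenvalue.*

*Proof.* Suppose it has at least two. Since $\bar Y\ge0$ has trace $1$, there is a rank one projection $\Pi$ with
$$z\Pi=-2\sigma\Pi,\qquad\sigma\ge0,\qquad y:=\langle\bar Y,\Pi\rangle\le\tfrac12 .$$
Put $x=\langle\bar X,\Pi\rangle$. Cauchy–Schwarz and the integral of (1) give
$$\sigma^2\le xy,\qquad(m+1)x+y=k+H\sigma .\tag{12}$$
In particular $x\le\frac18$.

By (1) and (2), the identity $\int X\circ LZ=\int LX\circ Z$ reads
$$\overline{qZ}=2mz-2Hd .\tag{13}$$
Expand the stability inequality $Q((Z-z)\Pi)\ge0$ using (8) and (13). Since $\bar q\ge m$, we get
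$$H\sigma(1+2y-2x)+2\kappa y\le(4m-\bar q)\sigma^2\le3m\sigma^2 .\tag{14}$$

If $\sigma=0$, then $y=0$, and so $\langle Z,\Pi\rangle\equiv0$. Then (13) gives $x=0$, contradicting (12). Hence $\sigma>0$, and (14) gives $H\le4m\sigma$.

By (12), $3m\sigma^2\le3y(k+H\sigma)$. So (14) also gives
$$H\sigma(1-y-2x)\le(k+2)y\le3 .$$
Thus $H\sigma\le12$, and $H^2\le4mH\sigma\le48m$, a contradiction. ∎

*Proof of Theorem C.* Divide all volumes and perimeters by $|M|$. The isoperimetric profile $I_M$ is continuous and is realized by isoperimetric regions, so it is strictly concave. Since $\mathrm{Ric}\ge N$, the Bakry–Ledoux inequality [BL] gives $I_M\ge\sqrt N\,\gamma$, where $\gamma$ is the Gaussian isoperimetric profile.

Substituting $r=\pi/2-s/\sqrt N$ in $P(r)$ shows that, for fixed $v$, $I(v)/\sqrt N\to\gamma_k(v)$ as $n\to\infty$. Here $\gamma_k(v)=\psi(s)$, where $\psi$ is the probability density on $(0,\infty)$ proportional to $s^\kappa e^{-s^2/2}$, and $\int_s^\infty\psi=v$.

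Both $\gamma(v)$ and $\gamma_k(v)$ are asymptotic to $v\sqrt{2\log(1/v)}$ as $v\to0$. We can therefore fix $c\in(0,\frac14)$ with $\gamma(2c)-\gamma_k(c)>8c$ for $k=2,4$. By concavity and $I_M\le I$, every isoperimetric region of volume $c$ satisfies, for large $n$,
$$8\sqrt N\le\frac{I_M(2c)-I_M(c)}c\le H\le\frac{I_M(c)}c=O(\sqrt N).$$
For large $n$, Lemmas 13 and 12 show that it is a ball, of some radius $r_1<r_*$. So $I_M(c)=I(c)$, and $I_M\le I$ gives $I_M'(c^-)\ge h(r_1)$. Lemma 10 then shows that all isoperimetric regions of smaller volume are balls.

Finitely many spaces remain. In each of them, the diameter of an isoperimetric region $E$ tends to zero with its volume [MJ]. Also $H>0$ below half volume, by the strict concavity and symmetry of $I_M$. The divergence theorem gives
$$\int_\Sigma Z=2k\int_E\big(\mathbf 1-(n+1)X\big).$$
When $E$ has small diameter, this matrix has exactly one nonpositive eigenvalue, so $E$ is a ball by Lemma 12. Decreasing $c$ finitely many times completes the proof. ∎
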